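\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{decomposability \\for polynomials in free variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every square matrix over the complex group ring of a free group, and every square matrix of polynomials in free semicircular variables, is decomposable in the sense of Foia\c{s}. Each such operator is also the sum of a normal and a quasinilpotent element of the von Neumann algebra it generates. The proof rests on a matrix form of a resolvent calculation for the bi-free partial $S$-transform, which shows that approximate eigenvectors at two typical points are asymptotically orthogonal.
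\end{abstract}
\maketitle

\section{introduction}

This paper is concerned with the local spectral theory of nonnormal polynomials in free random variables. A Hilbert space operator $T$ is \emph{decomposable} if, for every cover of $\C$ by open sets $U_1,U_2$, the space is the algebraic sum of closed invariant subspaces $X_1,X_2$ with $\sigma(T|X_j)\subset U_j$. This property is the standard substitute for the spectral theorem when normality is absent \cite{LN}.

Dykema and Haagerup \cite{DH} proved that the circular operator, and more generally every DT-operator, is decomposable. They used an upper triangular model, which also displays these operators as normal plus quasinilpotent. For an arbitrary element $T$ of a II$_1$ factor, Haagerup and Schultz \cite{HS} constructed invariant subspaces that localize the Brown measure, though not always the spectrum. In the resulting Schur form $T=N+Q$ of \cite{DSZ}, the convergence $|Q^m|^{1/m}\to0$ is guaranteed only in the strong operator topology. The questions of when $T$ is decomposable and when $Q$ is quasinilpotent were taken up in \cite{DNZ}; see \cite{Karri} for algebras of type I. A general polynomial in free variables has no known triangular model, and to our knowledge both questions have remained open for such polynomials. Recent work on them deals with the spectrum \cite{Miyagawa} and with convergence to the Brown measure \cite{CKMYZ}.

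We approach these questions through a calculation of Huang and Wang \cite[Proposition 2.8]{HW}, which builds on \cite{Haagerup,part2,part3}. To carry the multiplicativity of the bi-free partial $S$-transform across the unit circle, they reflect one variable, thereby reversing the order of a product, and expand two resolvents into alternating words of centered resolvents. A word pairs only with its mirror image, so the result is a geometric series. We run this calculation with matrix coefficients, pairing the expansion attached to $T-z$ with the adjoint of the one attached to $T-w$. The ratio of the series becomes a linear map
\[
\Phi(\Gamma)=\sum\nolimits_r\Theta_r\Gamma\,\Theta_r'^{\,*}
\]
on matrices. An overlap between approximate eigenvectors at $z$ and $w$ produces a fixed point of such a map, and a determinant argument shows that this is rare.

The tools are collected in Section 2, and the main results are in Sections 3 and 4. Let $T$ be a square matrix of polynomials either in free semicircular variables or in two free finite dimensional algebras. Theorem 3.2 gives the asymptotic orthogonality just described. From it we derive in Theorem 4.2 the estimate
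\begin{equation}
\|f(z_0)\|\le C\delta^{-p}\max_{|z-z_0|\le\delta}\|(T-z)f(z)\|,\qquad z_0\in\C,\ 0<\delta\le1,\label{eq:main}
\end{equation}
for holomorphic vector-valued functions $f$, and hence the decomposability of $T$. Corollary 4.3 covers convolution operators on free groups and on all groups that are virtually $\mathbb{F}\times\mathbb{Z}^l$ with $\mathbb F$ free. Theorem 4.6 provides the Schur form with a quasinilpotent $Q$.

Two limitations should be noted. The results do not extend to the norm closure of the polynomials (Example 4.7). Also, while DT-operators are strongly decomposable, we obtain the decomposability of the spectral parts of $T$ only for sets with a thin boundary (Lemma 4.5).

\section{preliminaries}

\subsection{Free variables}

Throughout, $\A$ is a unital $*$-algebra of one of two kinds.
\begin{enumerate}
\item[(\textbf{F})] $\A$ is the algebraic free product of finite dimensional $C^*$-algebras $\A_1,\A_2\ne\C$ with faithful tracial states, and $\tau$ is the free product trace.
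\item[(\textbf{S})] $\A$ is generated by $s_r=\ell_r+\ell_r^*$, $1\le r\le d$, where the $\ell_r$ are the creation operators on the full Fock space of $\C^d$, and $\tau$ is the vacuum state.
\end{enumerate}
We let $\A$ act on $L^2=L^2(\A,\tau)$, where it generates a tracial von Neumann algebra. Matrix algebras carry their normalized traces, and $E=\mathrm{id}\otimes\tau$ is the entrywise expectation. A vector \emph{over} a Hilbert space $\N$ is an element of some $\C^k\otimes\N$; it has $k$ coordinates in $\N$.

Every bounded operator on $L^2$ acts on the ultrapower of $L^2$ along a fixed free ultrafilter on $\mathbb{N}$, and is reduced by the subspace $L^2$ of constant sequences. Let $\mathcal{H}$ be the orthogonal complement of this subspace. Finite rank operators on $L^2$ act as zero on $\mathcal{H}$.

In each case we shall use isometries $S_1,\dots,S_d$ with orthogonal ranges on a space $\mathcal{K}\subset\mathcal{H}$. A closed subspace $\N\subset\mathcal{K}$ is called \emph{reducing} if it reduces all $S_r$, and it determines an $\A$-invariant subspace $\widehat{\N}\subset\mathcal{H}$. In case (\textbf{S}) we simply take $\mathcal{K}=\mathcal{H}$, $S_r=\ell_r$, and $\widehat{\N}=\N$.

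In case (\textbf{F}), let $\{a_\alpha\}$ and $\{b_\beta\}$ be orthonormal bases of the trace zero subspaces $\A_1^\circ$ and $\A_2^\circ$. The alternating words in these letters, including the empty word, form an orthonormal basis of $L^2$. Let $e_j$ project onto the span of the words that do not begin with a letter from $\A_j$. Then
\begin{equation}
e_jxe_j=\tau(x)e_j\quad(x\in\A_j),\qquad1-e_1=\sum a_\alpha e_1a_\alpha^*,\qquad1-e_2=\sum b_\beta e_2b_\beta^*.\label{eq:jones}
\end{equation}
Since $e_1+e_2-1$ has rank one, we have $e_1+e_2=1$ on $\mathcal{H}$. Put $\mathcal{K}=e_1\mathcal{H}$, list the products $b_\beta a_\alpha$ as $g_1,\dots,g_d$, and set $S_r=g_r|\mathcal{K}$. By (\ref{eq:jones}), these are isometries of $\mathcal K$ with $\sum S_rS_r^*=1$. A reducing subspace $\N$ therefore satisfies $\A_2^\circ\A_1^\circ\N=\N$, where products denote linear spans. Hence
\[
\widehat{\N}=\N\oplus\A_1^\circ\N=\A_1\N=\A_2\A_1^\circ\N
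\]
is invariant under $\A$, $e_1$, and $e_2$. In both cases, the map $\N\mapsto\widehat{\N}$ preserves inclusions and orthogonal complements.

\subsection{Determinants and linearization}

For $x$ in a tracial von Neumann algebra, $\Delta(x)=\exp\tau(\log|x|)$ is the Fuglede--Kadison determinant and $\mu_x$ is the Brown measure, a probability measure on $\sigma(x)$. We use the following facts from \cite{Brown}.
\begin{enumerate}
\item[(\textbf{D1})] $\Delta$ is multiplicative, is upper semicontinuous in norm, and vanishes on operators with a nonzero kernel. For a block triangular operator, $\log\Delta$ and the Brown measure are the averages of those of the diagonal blocks, weighted by their sizes.
\item[(\textbf{D2})] One has $\log\Delta(x-w)=\int\log|\lambda-w|\,d\mu_x(\lambda)$. In particular, $\Delta(x-w)>0$ for almost every $w\in\C$.
\item[(\textbf{D3})] One has $\tau(x^m)=\int\lambda^m\,d\mu_x$ and $\int|\lambda|^{2m}\,d\mu_x\le\|x^m\|_2^2$ for $m\ge1$.
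\end{enumerate}

A matrix over $\A$ is \emph{linear} if its entries lie in $\A_1+\A_2$, respectively in the span of $1,s_1,\dots,s_d$. Repeated use of Higman's identity
\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}x-yy'&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y'&1\end{pmatrix}=\begin{pmatrix}x&y\\y'&1\end{pmatrix}
\]
turns any square matrix $X$ over $\A$ into a linear matrix $P=U_1(X\oplus1)U_2$, with $U_1,U_2$ invertible over $\A$. We call $P$ a \emph{linearization} of $X$. If $X$ ranges over the matrices built from a fixed finite set of monomials, then $P$ can be taken to depend affinely on $X$.

\begin{lem}
If $\mathcal{V}\subset\A$ is a finite dimensional subspace, then the positive operators in $M_n(\mathcal{V})$ form a real semialgebraic set.
\end{lem}
\begin{proof}
By the Tarski--Seidenberg theorem \cite{BCR}, real quantifiers preserve semialgebraicity. A selfadjoint $X$ is positive exactly when $X+t$ is invertible for all $t>0$. Linearizing, and replacing $P$ by $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$, we are left to show that invertibility of a linear selfadjoint matrix $H$ is a semialgebraic condition.

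Let $G(\zeta)=E[(\zeta-H)^{-1}]$ for $\Im\zeta>0$. In case (\textbf{S}), where $H=h_0+\sum h_r\otimes s_r$, the matrix $G=G(\zeta)$ is the unique solution with $\Im G<0$ of
\begin{equation}
G^{-1}=\zeta-h_0-\sum\nolimits_r h_rGh_r,\label{eq:dyson}
\end{equation}
see \cite{HRS}. In case (\textbf{F}), write $H=H_1+H_2$ with $H_j$ selfadjoint over $\A_j$, and put $k_j(\omega)=E[(\omega-H_j)^{-1}]^{-1}-\omega$. By \cite{BMS}, we have $G(\zeta)=E[(\omega-H_1)^{-1}]$, where $\omega$ is the unique solution with $\Im\omega>0$ of $\omega=\zeta+k_2(\zeta+k_1(\omega))$. The maps $k_j$ are rational because $\dim\A_j<\infty$. So in both cases $G$ is a semialgebraic function of $(H,\zeta)$. By Stieltjes inversion and faithfulness of the trace, $H$ is invertible if and only if there is $c>0$ with $c\,|\Im\tr G(x+iy)|\le y$ for all $|x|<c$ and $y>0$.
\end{proof}

\subsection{Two-band moments and fixed vectors}

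By a \emph{tuple} we mean $\Theta=(\Theta_1,\dots,\Theta_d)\in M_k(\C)^d$ for some $k$. It is \emph{irreducible} if the $\Theta_r$ have no common nontrivial invariant subspace. Every tuple is similar to a block upper triangular one with irreducible diagonal blocks. We fix such a form for each tuple and call these its \emph{blocks}. For two tuples, set
\[
\Phi_{\Theta,\Theta'}(\Gamma)=\sum\nolimits_r\Theta_r\Gamma\,\Theta_r'^{\,*}.
\]
In case (\textbf{F}), if $W=\sum\Theta_r\otimes g_r$ and $W'=\sum\Theta'_r\otimes g_r$, then orthonormality of alternating words gives
\begin{equation}
E\left[W^m\,\Gamma\,(W'^{\,*})^l\right]=\delta_{m,l}\,\Phi_{\Theta,\Theta'}^m(\Gamma),\qquad m,l\ge0.\label{eq:twoband}
\end{equation}
This is the matrix form of the pairing used in \cite[Lemma 2.2 and Proposition 2.8]{HW}.

\begin{defn}
Put $\Theta(S)=\sum\Theta_r\otimes S_r$. A \emph{fixed vector} of $\Theta$ is a nonzero vector $v$ over $\mathcal{K}$ with $\Theta(S)v=v$. We also define a matrix over $\A$ by
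\[
D(\Theta)=\begin{cases}
1-\sum\Theta_r\otimes g_r & \text{in case (\textbf{F})};\\
1+\sum\Theta_r^2-\sum\Theta_r\otimes s_r & \text{in case (\textbf{S})}.
\end{cases}
\]
\end{defn}

A fixed vector satisfies $S_r^*v=\Theta_rv$, and $D(\Theta)v=0$ in both cases. The map $D$ respects similarity and block triangular form. If $\Theta$ has a fixed vector over $\N$, then so does one of its blocks: take the last nonzero component of the vector in the triangular form.

The next lemma is essentially known from the theory of finitely correlated representations \cite{BJKW,DKS}; compare \cite{KS} for free groups.

\begin{lem}
Let $v,v'$ be fixed vectors of irreducible tuples $\Theta,\Theta'$ that are not similar. Then the reducing subspaces generated by the coordinates of $v$ and by those of $v'$ are orthogonal.
\end{lem}
\begin{proof}
Since the $S_r$ are isometries with orthogonal ranges, the Gram matrix $\Gamma(v,v')=[\langle v_a,v'_b\rangle]_{a,b}$ is a fixed point of $\Phi_{\Theta,\Theta'}$. For the same reason $\Theta_r\Gamma(v,v)\Theta_r^*\le\Gamma(v,v)$. Thus the range of $\Gamma(v,v)$ is invariant under $\Theta$, and $\Gamma(v,v)$ is invertible. After similarities we may assume $\Gamma(v,v)=1$ and $\Gamma(v',v')=1$, so that $\sum\Theta_r\Theta_r^*=1$ and $\sum\Theta'_r\Theta_r'^{\,*}=1$.

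Suppose $\Gamma(v,v')\ne0$, and let $\Gamma$ be a multiple of it with norm one. The form
\[
q(\xi,\eta)=\|\xi\|^2+\|\eta\|^2-2\Re\langle\Gamma\eta,\xi\rangle\ge(\|\xi\|-\|\eta\|)^2
\]
has a nonzero null space $L$, on which both coordinate projections are injective. The identity $q(\xi,\eta)=\sum q(\Theta_r^*\xi,\Theta_r'^{\,*}\eta)$ shows that $L$ is invariant under every $\Theta_r^*\oplus\Theta_r'^{\,*}$. By irreducibility, both projections are onto. So $L$ is the graph of a similarity, a contradiction.

The spans $K,K'$ of the coordinates of $v,v'$ are therefore orthogonal. They are invariant under all $S_r^*$, so the reducing subspaces they generate are spanned by the spaces $S_\mu K$ and $S_\nu K'$, where $S_\mu,S_\nu$ are words in the $S_r$. Each $S_\nu^*S_\mu$ is zero, a word, or the adjoint of a word. Hence $S_\mu K\perp S_\nu K'$.
\end{proof}

A unital $*$-homomorphism $\rho$ from $\A$ into a tracial von Neumann algebra is called \emph{admissible} if, in case (\textbf{F}), it preserves the trace on $\A_1$ and on $\A_2$. In case (\textbf{S}) no condition is imposed. The following compression argument goes back to Choi \cite{Choi}.

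\begin{lem}
If $\Theta$ has a fixed vector, then $\Delta(\rho(D(\Theta)))=0$ for some admissible $\rho$.
\end{lem}
\begin{proof}
Let $K$ be the span of the coordinates of a fixed vector $v$. In case (\textbf{S}), let $\rho(s_r)$ be the compression of $s_r$ to the finite dimensional space $K$. As $D(\Theta)$ is linear, $\rho(D(\Theta))v=0$.

In case (\textbf{F}), put $K_1=\A_1K$ and $K_2=\A_2K_1$. Let $\iota$ be a nonunital embedding of the matrix algebra $B(K_2)$ in a II$_1$ factor $(\mathcal{R},\tau')$. For $x\in\A_j$, define $\rho_j^0(x)=\iota(x|K_j\oplus0)$. If $\tau'(\iota(1))$ is small, then $\tau-\tau'\circ\rho_j^0$ is a positive trace on $\A_j$. It is therefore of the form $\tau'\circ\rho_j^1$ for a $*$-homomorphism $\rho_j^1:\A_j\to\mathcal{R}$ with $\rho^1_j(1)=1-\rho_j^0(1)$. The maps $\rho_j^0+\rho_j^1$ define an admissible $\rho$, and $\rho(x)\iota(y)=\iota(xy)$ whenever $x\in\A_j$ and $y\in B(K_2)$ has range in $K_j$. For a unit vector $\xi\in K_2$, it follows that $\rho(D(\Theta))$ annihilates the nonzero column with entries $\iota(\langle\cdot,\xi\rangle v_a)$. Now apply (\textbf{D1}).
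\end{proof}

\section{approximate eigenvectors}

We first attach a tuple to each injective matrix. The tuple will control both the kernel of the matrix over $\mathcal{H}$ and its determinant in admissible representations.

\begin{prop}
Let $X$ be a square matrix over $\A$ that is injective over $L^2$. There is a tuple $\Theta$ with the following properties.
\begin{enumerate}
\item If $\N$ is reducing and $X$ annihilates a nonzero vector over $\widehat{\N}$, then $\Theta$ has a fixed vector over $\N$.
\item If $\rho$ is admissible and $\Delta(\rho(D(\Theta)))=0$, then $\Delta(\rho(X))=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We may replace $X$ by a linearization $P$.

\emph{Case} (\textbf{F}). Write $P=P_1+P_2$ with $P_j$ over $\A_j$. Row and column operations turn $P\oplus1$ into $\widetilde P=\left(\begin{smallmatrix}P_1&-1\\P_2&1\end{smallmatrix}\right)$. It thus suffices to treat the injective matrix
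\[
H=\widetilde P^*\widetilde P=Q_1+Q_2,\qquad0\le Q_j\in M_k(\A_j).
\]
Fix $\eps\in(0,1]$. For positive definite $\omega\in M_k(\C)$, the matrix $h_j(\omega)=E[(\omega+Q_j)^{-1}]^{-1}-\omega$ lies between $0$ and $\|H\|$. Brouwer's theorem gives $\omega_1,\omega_2\ge\eps$ with $\omega_1=\eps+h_2(\omega_2)$ and $\omega_2=\eps+h_1(\omega_1)$. Put $F=\omega_1+\omega_2-\eps$, so that $E[(\omega_j+Q_j)^{-1}]=F^{-1}$, and introduce
\[
B_j=F^{1/2}(\omega_j+Q_j)^{-1}F^{1/2},\qquad Y_j=B_j-1,\qquad W=Y_2Y_1.
\]
The $Y_j$ are centered, so $1-W=D(\Theta^\eps)$ for a tuple $\Theta^\eps$. Each $B_j$ is positive with trace one in the finite dimensional algebra $M_k(\A_j)$. Hence $\|B_j\|\le\kappa$ with $\kappa$ independent of $\eps$. We have the factorization (cf. \cite{Haagerup})
\begin{equation}
F^{-1/2}(H+\eps)F^{-1/2}=B_1^{-1}+B_2^{-1}-1=B_2^{-1}(1-W)B_1^{-1}.\label{eq:factor}
\end{equation}

We next sum the geometric series in $W$. Let $\gamma_j=F^{-1/2}\omega_jF^{-1/2}$. From $\gamma_j\le B_j^{-1}$ we get $E[B_j\gamma_jB_j]\le1$, that is, $E[Y_j\gamma_jY_j]\le1-\gamma_j$. Since $\gamma_1+\gamma_2=1+\eps F^{-1}$, there is $\theta=\theta(\eps)\in(0,1)$ with
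\[
E[Y_1\gamma_1Y_1]\le\theta\gamma_2,\qquad E[Y_2\gamma_2Y_2]\le\theta\gamma_1.
\]
As $\Phi_{\Theta^\eps,\Theta^\eps}(\Gamma)=E[Y_2E[Y_1\Gamma Y_1]Y_2]$, formula (\ref{eq:twoband}) yields $\|W^m\|_2=O(\theta^m)$. The operator $1-W$ is invertible by (\ref{eq:factor}), so $(1-W)^{-1}=\sum W^m$ in the $2$-norm. Nonempty alternating words in $Y_1,Y_2$ are centered, whence $E[B_1(1-W)^{-1}B_2]=1$. Inverting (\ref{eq:factor}) and using the injectivity of $H$, we obtain
\begin{equation}
\eps F^{-1}=E[\eps(H+\eps)^{-1}]\to0\qquad(\eps\to0).\label{eq:small}
\end{equation}
Choose a sequence $\eps\to0$ along which $Y_j\to Z_j$ for $j=1,2$, and let $\Theta=\lim\Theta^\eps$.

By (\textbf{D3}), the measure $\mu_W$ is supported in $\{|\lambda|\le\theta\}$ and satisfies $\int\lambda^m\,d\mu_W=0$ for $m\geq1$. So $\Delta(1-W)=1$ by (\textbf{D2}). An admissible $\rho$ preserves the determinants of $F$, $B_1$, and $B_2$. Comparing (\ref{eq:factor}) with its image under $\rho$, we find
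\[
\Delta(\rho(H))\le\Delta(\rho(H)+\eps)=\Delta(H+\eps)\,\Delta(\rho(1-W))\le(\|H\|+1)\,\Delta(\rho(D(\Theta^\eps))).
\]
Upper semicontinuity now gives (2).

For (1) we use a sum of squares in the spirit of \cite{Lehner}. Since $e_jB_je_j=e_j$ and $e_1+e_2=1$ on $\mathcal{H}$, the identity
\[
F^{-1/2}(H+\eps)F^{-1/2}=\sum_{j=1}^2(1-B_je_j)^*B_j^{-1}(1-B_je_j)
\]
holds over $\mathcal{H}$. Let $u\ne0$ be a vector over $\widehat{\N}$ with $Hu=0$. Evaluating at the unit vector $v_\eps=F^{1/2}u/\|F^{1/2}u\|$ gives
\[
\sum_{j=1}^2\|(1-B_je_j)v_\eps\|^2\le\frac{\kappa\eps\|u\|^2}{\|F^{1/2}u\|^2}\le\kappa\|\eps F^{-1}\|.
\]
The $v_\eps$ lie in the finite dimensional space $M_k(\C)u$, so along our sequence they have a limit point $v$ of norm one. By (\ref{eq:small}), $v=(1+Z_j)e_jv$ for $j=1,2$. This means $e_2v=Z_1e_1v$ and $e_1v=Z_2e_2v$. Thus $e_1v$ is nonzero, and it is a fixed vector of $\Theta$ over $\N$.

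\emph{Case} (\textbf{S}). In a finite von Neumann algebra, $P^*$ is injective together with $P$. It therefore suffices to treat the injective matrix
\[
H=\begin{pmatrix}0&P\\P^*&0\end{pmatrix}=h_0+\sum h_r\otimes s_r.
\]
Let $G=E[(i\eps-H)^{-1}]$, $V=-\Im G$, and $U=\Im(G^{-1})$. Then $V=GUG^*=G^*UG$, and (\ref{eq:dyson}) gives $U=\eps+\sum h_rVh_r$. Also, $\eps V=E[\eps^2(H^2+\eps^2)^{-1}]\to0$ as $\eps\to0$. Define
\[
\Theta'_r=V^{-1/2}Gh_rV^{1/2},\qquad\Theta''_r=U^{1/2}G^*h_rU^{-1/2}.
\]
The relations between $U$ and $V$ imply $\sum\Theta_r'\Theta_r'^{\,*}\le1$ and $\sum\Theta_r''^{\,*}\Theta_r''\le1$. In particular, $\Theta''(S)$ is a contraction. Let $\Theta$ be the limit of $\Theta^\eps=\Theta'\oplus\Theta''$ along some sequence $\eps\to0$.

By (\ref{eq:dyson}) and its adjoint, $D(\Theta')$ is similar to $G(i\eps-H)$, and $D(\Theta'')$ is similar to $G^*(-i\eps-H)$. Hence
\begin{equation}
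\Delta(\rho(D(\Theta^\eps)))\ge\Delta(G)\,\Delta(\rho(H)).\label{eq:detS}
\end{equation}
To bound $\Delta(G)$ from below, we use the identity (cf. \cite{MS,Kargin})
\[
\log\Delta(i\eps-H)=-\log\Delta(G)+\tfrac12\Re\sum\tr(Gh_rGh_r).
\]
Indeed, differentiating (\ref{eq:dyson}) shows that both sides have $\eps$-derivative $\Re(i\tr G)$, and both equal $\log\eps+o(1)$ as $\eps\to\infty$. The last sum equals $\sum\tr(\Theta_r'^{\,2})$ and so has modulus at most one. Thus $\Delta(G)\ge e^{-1/2}/(\|H\|+\eps)$, and (2) follows from (\ref{eq:detS}) and upper semicontinuity.

Finally, (\ref{eq:dyson}) gives the factorization
\[
i\eps-H=\Big(1-\sum h_rG\otimes S_r^*\Big)\,G^{-1}\Big(1-\sum Gh_r\otimes S_r\Big)
\]
over $\mathcal{H}$. Given $u\ne0$ over $\N$ with $Hu=0$, put
\[
x=V^{-1/2}u,\qquad y=U^{-1/2}G^{-1}\Big(1-\sum Gh_r\otimes S_r\Big)u.
\]
Then $(1-\Theta''(S)^*)y=i\eps U^{-1/2}u$. Since $V=GUG^*$ and $U\ge\eps$, we get
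\[
\|(1-\Theta'(S))x\|=\|y\|,\qquad\|(1-\Theta''(S)^*)y\|\le\sqrt{\eps}\,\|u\|\le\|\eps V\|^{1/2}\|x\|.
\]
The vectors $x,y$ lie over a finite dimensional subspace of $\N$ that does not depend on $\eps$. If $\liminf\|y\|/\|x\|=0$ along our sequence, then some limit point of $x/\|x\|$ is a fixed vector of $\lim\Theta'$. Otherwise, a limit point of $y/\|y\|$ is fixed by the adjoint of the contraction $\lim\Theta''(S)$, and hence by the contraction itself. Either way, $\Theta$ has a fixed vector over $\N$.
\end{proof}

We can now prove the orthogonality theorem. By (\textbf{D1}) and (\textbf{D2}), its hypothesis holds for almost every $z$.

\begin{thm}
Let $T\in M_n(\A)$, and suppose that $T-z$ is injective over $L^2$. Then almost every $w\in\C$ has the following property: if $u_m,u_m'$ are bounded sequences of vectors over $L^2$ with $(T-z)u_m\to0$ and $(T-w)u'_m\to0$, then $\langle u_m,u_m'\rangle\to0$.
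\end{thm}
\begin{proof}
For each $\lambda$ such that $T-\lambda$ is injective over $L^2$, let $\Theta^\lambda$ be the tuple that Proposition 3.1 attaches to $T-\lambda$. Let $\mathcal{F}_\lambda$ be the finite set of those blocks of $\Theta^\lambda$ that have a fixed vector, and let $\N_\lambda$ be the reducing subspace generated by the coordinates of all fixed vectors of these blocks. Then $\Theta^\lambda$ has no fixed vector over $\mathcal{K}\ominus\N_\lambda$. By Proposition 3.1 (1) and injectivity over $L^2$, the whole kernel of $T-\lambda$ over the ultrapower lies over $\widehat{\N}_\lambda$.

For each $\Xi\in\mathcal{F}_z$, use Lemma 2.4 to choose an admissible $\rho_\Xi$ with $\Delta(\rho_\Xi(D(\Xi)))=0$. By (\textbf{D2}), for almost every $w$ the matrix $T-w$ is injective over $L^2$ and
\begin{equation}
\Delta(\rho_\Xi(T)-w)>0,\qquad\Xi\in\mathcal{F}_z.\label{eq:generic}
\end{equation}
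Fix such a $w$. If some $\Xi\in\mathcal{F}_z$ were similar to a block of $\Theta^w$, then $\Delta(\rho_\Xi(D(\Theta^w)))=0$ by (\textbf{D1}), and Proposition 3.1 (2) would contradict (\ref{eq:generic}). Lemma 2.3 therefore gives $\N_z\perp\N_w$. So the kernels of $T-z$ and $T-w$ over the ultrapower are orthogonal. Applying this to all subsequences of $(u_m,u_m')$ finishes the proof.
\end{proof}

\begin{example}
Exceptional points $w\ne z$ do occur. Let $c$ be circular and $T=\left(\begin{smallmatrix}c&1\\0&c+1\end{smallmatrix}\right)$. If $\xi_m$ are unit vectors with $(c-z)\xi_m\to0$, then $(\xi_m,0)$ and $(\xi_m,\xi_m)$ are approximate eigenvectors of $T$ at $z$ and $z+1$, and their inner product is one.
\end{example}

\section{decomposability}

\begin{defn}
An operator $T$ has \emph{Bishop's property} $(\beta)$ if, for vector-valued holomorphic functions $f_m$ on any open set, the locally uniform convergence $(T-z)f_m(z)\to0$ implies $f_m\to0$ locally uniformly. We say that $T$ has $(\beta)$ \emph{of polynomial order} if there are $C,p>0$ such that (\ref{eq:main}) holds whenever $f$ is holomorphic near the disk $|z-z_0|\le\delta$.
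\end{defn}

The second property implies the first, and both pass to restrictions to closed invariant subspaces. A Hilbert space operator $T$ is decomposable if and only if both $T$ and $T^*$ have property $(\beta)$ \cite[Sections 1.2 and 2.5]{LN}.

\begin{thm}
Every $T\in M_n(\A)$ has $(\beta)$ of polynomial order and is decomposable. The same is true of its image under any unital $*$-representation of $C^*(1,T)$. The constants in \emph{(\ref{eq:main})} can be chosen uniformly for $T$ in a bounded subset of $M_n(\mathcal{V})$, where $\mathcal{V}\subset\A$ is any finite dimensional subspace.
\end{thm}
\begin{proof}
Let $\mathcal{B}$ be a closed Euclidean ball in $M_n(\mathcal{V})$. Consider the statement
\begin{equation}
\|u\|^2\le K\|u-u'\|^2+c\left(\|(T-z)u\|^2+\|(T-w)u'\|^2\right)\quad\text{for all }u,u'.\label{eq:two}
\end{equation}
It expresses the positivity of a $2\times2$ matrix of polynomials in $T$ and $T^*$. It therefore passes to every representation, and by Lemma 2.1 it is a semialgebraic condition on $(T,z,w,K,c)$.

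If $(z,w)$ is as in Theorem 3.2, then (\ref{eq:two}) holds with $K=2$ and some $c$. Otherwise there would be unit vectors $u_m$ and vectors $u_m'$ with $\|u_m-u'_m\|^2\le1/2$, $(T-z)u_m\to0$, and $(T-w)u_m'\to0$, contrary to $\langle u_m,u_m'\rangle\to0$. Since $\|u'\|^2\le2\|u\|^2+2\|u-u'\|^2$, the inequality then holds with the constants $4$ and $4c$ for all matrices close enough to $T$.

For $0<\delta\le1$, let $c(\delta)$ be the infimum of all $c\geq1$ with this property: for every $T\in\mathcal{B}$ and $z_0\in\C$, there are $z,w$ at distance less than $\delta/40$ from $z_0$ that satisfy (\ref{eq:two}) with $K=4$. For large $|z_0|$ we may take $z=w=z_0$ and $c=1$. The previous paragraph and compactness thus show $c(\delta)<\infty$. The function $c(\delta)$ is nonincreasing and semialgebraic. A semialgebraic function of one variable grows at most polynomially \cite[Section 2.6]{BCR}, so there are $C_1,p>0$ with $\sqrt{2c(\delta)}<C_1\delta^{-p}$ on $(0,1]$.

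Now let $f$ be holomorphic near the disk $|z-z_0|\le\delta$. Denote by $M$ and $M'$ the maxima of $\|f(z)\|$ and $\|(T-z)f(z)\|$ on this disk. By the Schwarz lemma, $\|f(z)-f(z_0)\|\le M/20$ when $|z-z_0|\le\delta/40$. Taking $u=f(z)$ and $u'=f(w)$ in (\ref{eq:two}), we get
\[
\|f(z_0)\|\le\frac{M}{20}+2\cdot\frac{M}{10}+C_1\delta^{-p}M'=\frac M4+C_1\delta^{-p}M'.
\]
We remove $M$ by an iteration in the manner of \cite{Domar}. Let $\delta_j=\delta/(2j^2)$, so that $\sum\delta_j<\delta$, and let $z_j$ maximize $\|f\|$ on the disk $|z-z_{j-1}|\le\delta_j$. The last inequality, applied on this disk, gives $\|f(z_{j-1})\|\le\|f(z_j)\|/4+C_1\delta_j^{-p}M'$. Since $\|f(z_j)\|\le M$ for all $j$, we conclude that
\[
\|f(z_0)\|\le C_1\delta^{-p}M'\sum_{j=1}^\infty4^{1-j}(2j^2)^p.
\]
This is (\ref{eq:main}). It applies equally to $T^*$, so $T$ is decomposable.
\end{proof}

Property $(\beta)$ of polynomial order passes to direct sums and direct integrals when the constants are uniform. To see this, it is enough to consider polynomials $f$. Apply (\ref{eq:main}) in each fiber with radius $\delta/2$, bound the square of the maximum by four times the mean square over the disk of radius $\delta$, and integrate over the fibers.

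\begin{cor}
Suppose a group $\Lambda$ has a finite index subgroup $\Lambda_0\cong\mathbb{F}\times\mathbb{Z}^l$, where $\mathbb{F}$ is free and $l\ge0$. Then every $T\in M_n(\C\Lambda)$, acting on $\ell^2(\Lambda)^n$, has $(\beta)$ of polynomial order and is decomposable.
\end{cor}
\begin{proof}
A choice of coset representatives turns $T$ into a matrix over $\C\Lambda_0$. The Fourier transform on $\mathbb{Z}^l$ writes this matrix as a direct integral of matrices over $\C\mathbb{F}$, with bounded coefficients and a common finite support. The subgroup generated by this support embeds in $\mathbb{Z}_2*\mathbb{Z}_3$, whose group ring is of type (\textbf{F}). Group embeddings induce embeddings of reduced $C^*$-algebras, so Theorem 4.2 applies to the fibers with uniform constants.
\end{proof}

We turn to the Schur form. \emph{From here through Theorem 4.6, $T$ is an element of a} II$_1$ \emph{factor such that $T$ and $T^*$ have $(\beta)$ of polynomial order.} This includes all matrices over $\A$ and over $\C\Lambda$ as above. Indeed, a tracial von Neumann algebra embeds in a II$_1$ factor, and each of its normal representations is contained in a multiple of the standard one.

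We recall the results of \cite{HS}. For each Borel set $B\subset\C$, there is a largest $T$-invariant projection $P(T,B)$ in the factor such that the Brown measure of $T|P(T,B)$ is concentrated on $B$. It belongs to $W^*(T)$, increases with $B$, and has trace $\mu_T(B)$. The Brown measure of $T|P(T,B)$ is the normalized restriction $\mu_T|B$, and
\[
1-P(T,B)=P(T^*,\{\bar z:z\notin B\}).
\]
Moreover, by \cite[Section 9]{HS}, a decomposable $T$ satisfies $\sigma(T)=\supp\mu_T$, and $\sigma(T|P(T,F))\subset F$ for every closed set $F$.

\begin{cor}
For every Borel set $B$, we have $\sigma(T|P(T,B))=\supp(\mu_T|B)$.
\end{cor}
\begin{proof}
Let $F=\supp(\mu_T|B)$, so that $P(T,B)\le P(T,F)$. For $z\notin F$, the operator $T-z$ is bounded below on the range of $P(T,B)$, and by finiteness it is invertible there. The reverse inclusion holds because a Brown measure is carried by the spectrum.
\end{proof}

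Write $I(B)=\int_\C\log^+(1/\operatorname{dist}(z,\partial B))\,dA(z)$, where $dA$ is area measure.

\begin{lem}
Let $B\subset B'$ be Borel sets with $I(B),I(B')\le I<\infty$, and let $R$ be the compression of $T$ to $P(T,B')-P(T,B)$. Then $R$ is decomposable and $\sigma(R)\subset\overline{B'\setminus B}$. For $0<\delta\le1$, there is a constant $K$, depending only on $T$, $I$, and $\delta$, such that $\|(R-z_0)^{-1}\|\le K$ whenever $\operatorname{dist}(z_0,B'\setminus B)>2\delta$.
\end{lem}
\begin{proof}
Write $T=\left(\begin{smallmatrix}T_1&T_{12}\\0&T_2\end{smallmatrix}\right)$ with respect to $P(T,B)$, and let $C,p$ serve in (\ref{eq:main}) for both $T$ and $T^*$. Suppose $g$ is holomorphic near the disk $|z-z_0|\le2\delta$, with $\|(T_2-z)g(z)\|\le1$ on this disk. For $\zeta\notin\partial B$ with $|\zeta-z_0|<\delta$, put $t=\min\{\delta,\operatorname{dist}(\zeta,\partial B)/2\}$. We claim that $\|g(\zeta)\|\le Ct^{-p}$.

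If $\zeta\notin B$, then $T_1-z$ is invertible for $|z-\zeta|\le t$ by Corollary 4.4. The claim follows from (\ref{eq:main}) with $f=(-(T_1-z)^{-1}T_{12}g,\,g)$. If $\zeta\in B$, then $T_2^*-z$ is invertible for $|z-\bar\zeta|\le t$ by Corollary 4.4 for $T^*$. Applying (\ref{eq:main}) for $T^*$ to the functions $(T_2^*-z)^{-1}x$ gives $\|(T_2-\zeta)^{-1}\|\le Ct^{-p}$, and the claim follows again.

The function $\log\|g\|$ is subharmonic, and
\[
\log(1/t)\le\log(2/\delta)+\log^+(1/\operatorname{dist}(\zeta,\partial B)).
\]
Averaging over $|\zeta-z_0|<\delta$ and using homogeneity, we obtain $K=K(T,I,\delta)$ with
\begin{equation}
\|g(z_0)\|\le K\max_{|z-z_0|\le2\delta}\|(T_2-z)g(z)\|,\qquad z_0\in\C.\label{eq:quot}
\end{equation}
Since $R$ is a restriction of $T_2$, it satisfies (\ref{eq:quot}) as well and has property $(\beta)$. The same argument for $T^*$ and the set $\{\bar z:z\notin B'\}$ gives $(\beta)$ for $R^*$. So $R$ is decomposable, and $\sigma(R)=\supp\mu_R$. By (\textbf{D1}), $\mu_R$ is a multiple of $\mu_T|(B'\setminus B)$. The resolvent bound is (\ref{eq:quot}) with $g(z)=(R-z)^{-1}x$.
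\end{proof}

\begin{thm}
There are $N,Q\in W^*(T)$ with $T=N+Q$, where $N$ is normal with distribution $\mu_T$ and $\sigma(Q)=\{0\}$.
\end{thm}
\begin{proof}
We construct $N$ as in \cite{DSZ}, using a dyadic ordering. Divide a half-open square containing $\sigma(T)$ into half-open dyadic squares $J_{m,1},\dots,J_{m,4^m}$ of generation $m$, where $J_{m+1,4j-3},\dots,J_{m+1,4j}$ are the quarters of $J_{m,j}$. Let $c_{m,j}$ be the center of $J_{m,j}$, and put
\[
B_{m,j}=J_{m,1}\cup\dots\cup J_{m,j},\quad E_{m,j}=P(T,B_{m,j})-P(T,B_{m,j-1}),\quad N_m=\sum\nolimits_jc_{m,j}E_{m,j}.
\]
The partitions $\{E_{m,j}\}_j$ of the identity refine one another, and $\tau(E_{m,j})=\mu_T(J_{m,j})$. So $N_m$ converges in norm to a normal operator $N$ that has distribution $\mu_T$ and commutes with all $E_{m,j}$.

Each $B_{m,j}$ is a union of at most three squares from each generation, and those of generation greater than $l$ lie in a single square of generation $l$. The $t$-neighborhood of $\partial B_{m,j}$ therefore has area at most $It$ for $0<t\le1$, with $I$ independent of $m$ and $j$. Hence $I(B_{m,j})\le I$.

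Set $Q=T-N$ and fix $\lambda\ne0$. The operator $Q-\lambda$ is upper triangular with respect to $\{E_{m,j}\}_j$, with diagonal blocks
\[
E_{m,j}(T-c_{m,j}-\lambda)E_{m,j}+(N_m-N)E_{m,j}.
\]
Apply Lemma 4.5 with $\delta=\min\{1,|\lambda|/4\}$. For large $m$, the first term is invertible in its corner, and its inverse is bounded independently of $m$ and $j$. The second term tends to zero in norm, uniformly in $j$. So for large $m$ all diagonal blocks are invertible, and therefore so is $Q-\lambda$.
\end{proof}

The conclusion of Theorem 4.2 cannot be improved to spectrality in the sense of Dunford, since the circular operator is not spectral \cite{DKU}. Our last example shows that the restriction to polynomials is also needed.

\begin{example}
Let $u,v$ be the generators of $C^*_r(\mathbb{F}_2)$, and let $T=uh$ with $h=|1+v|^{1/4}$. Then $T$ is not invertible, while $\|h^{-1}\|_2<\infty$. By \cite{HL}, the support of $\mu_T$ is the annulus with radii $\|h^{-1}\|_2^{-1}$ and $\|h\|_2$. Thus $\sigma(T)\ne\supp\mu_T$, and $T$ is not decomposable.
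\end{example}

\end{document}
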